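\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Aut}{Aut}

\title{The Hilbert scheme of $40$ points in $\A^3$ is irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In characteristic zero, every finite subscheme of degree at most $40$ of a smooth threefold is a limit of reduced ones. The same holds in all degrees for subschemes whose local plane sections have degree at most $8$. Both results come from estimates for the dimension of the punctual Hilbert scheme.
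\end{abstract}

\section{Introduction}

Write $H^d$ for the Hilbert scheme of $d$ points in $\A^3$. The reduced subschemes are dense in one of its components, the \emph{smoothable component}, which has dimension $3d$. This paper is about the following question.
\begin{center}
\emph{How large must $d$ be for $H^d$ to have a second component?}
\end{center}
Dimension three is the only one in which the answer is unknown. Hilbert schemes of points of the plane are irreducible by Fogarty~\cite{Fog}. In dimension four or more, irreducibility holds exactly for $d\le7$ \cite{Maz,IE,CEVV}. Iarrobino~\cite{Iar72,Iar84} showed that $H^d$ is reducible for $d\ge78$. Irreducibility for $d\le10$ follows from work of \v{S}ivic on commuting matrices~\cite{Siv12,BHJ}. Douvropoulos, Jelisiejew, N{\o}dland and Teitler~\cite{DJNT} proved it for $d=11$, and the range $12\le d\le77$ is recorded as open in~\cite{Siv26}.

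\begin{theorem}\label{main}
For $d\le40$, the Hilbert scheme of $d$ points on a smooth irreducible threefold is irreducible of dimension $3d$.
\end{theorem}

We do not settle the cases $41\le d\le77$. The method does give a criterion with no restriction on the degree.

\begin{theorem}\label{eight}
Let $Z\subset\A^3$ be a finite subscheme. Suppose that for each $p\in Z$ there is a function $f$ vanishing at $p$ with $\dim\mathcal O_{Z,p}/(f)\le8$. Then $Z$ is smoothable.
\end{theorem}

With $2$ or $3$ in place of $8$, this follows from results on commuting triples by Neubauer and Sethuraman~\cite{NS} and by \v{S}ivic~\cite{Siv12}.

Section~\ref{pre} fixes notation and Section~\ref{meth} contains the general estimates. Theorem~\ref{main} is proved in Section~\ref{cases} and Theorem~\ref{eight} in Section~\ref{last}.

The proof in~\cite{DJNT} goes through the possible Hilbert functions and constructs deformations for each. We count dimensions instead, in two steps.

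First, a nonsmoothable component of least degree must be large. Its dimension falls short of $3d$ by at most about twice the socle dimension of its general member (Proposition~\ref{lower}). This uses the projectivized universal ideal, as in the inductive arguments of Ellingsrud, Str{\o}mme and Lehn on surfaces~\cite{ES,EL}.

Second, no family of local schemes of degree at most $40$ is that large. We compare each family with a family of smaller degree, obtained by removing a socle element, a curvilinear piece, two socle layers, or a planar piece. This leads to Proposition~\ref{upper}, which is proved by induction, with cases according to the order of the ideal and the dimension of its socle. For $d\le11$ the dimension of the punctual Hilbert scheme was found by Jelisiejew and Keneshlou~\cite{JK}, also through tangent space estimates.

Throughout, $\kk$ is algebraically closed of characteristic zero. Smoothability is a local question that does not depend on the ambient smooth threefold (see~\cite[\S1]{DJNT}), so it suffices to treat $\A^3$.

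\section{Prerequisites}\label{pre}

\paragraph{Families and tangent vectors.}
Let $T=\kk[[x,y,z]]$, with maximal ideal $\m$. Let $S_i$ be the space of forms of degree $i$, and put $V=S_1$ and $N_i=\dim S_i$. We write $\ell$ for length and $\mu$ for the minimal number of generators. The \emph{order} of an ideal $I$ is the largest $s$ with $I\subset\m^s$. The order of an element of $T/I$ is defined in the same way.

A \emph{family of degree $d$} is an irreducible constructible set $Y$ of ideals of colength $d$ in $T$. Put
\[
\delta(Y)=3d-\dim Y .
\]
We write $I$ for a general member of $Y$, put $A=T/I$, and call the order $s$ of $I$ the order of $Y$. Further,
\[
I_i=I:\m^i,\quad A_i=T/I_i,\quad M_i=I_i/I_{i-1},\quad t_i=\dim M_i,\quad \mu_i=\mu(I_i),\quad \rho_i=\mu_i-t_i .
\]
Thus $\rho_i=\dim I_{i-1}/\m I_i$, and $t=t_1$ is the dimension of $\soc A$. The ideals $I_i$ form a family $Y_i$. Since $I_{i-1}$ is given by a subspace of $I_i/\m I_i$,
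\begin{equation}\label{layer}
\delta(Y_{i-1})\ge\delta(Y_i)+t_i(3-\rho_i).
\end{equation}

Replacing $Y$ by its $\Aut(T)$-orbit keeps the order and does not increase $\delta$. So the family to be estimated will always be assumed $\Aut(T)$-invariant. Then $x,y,z$ are general elements of $\m$ with respect to $I$.

A tangent vector to $Y$ at $I$ is a map $\phi\in\Hom(I,A)$. The colengths of the ideals $I+\m^i$ are constant near a general point, so
\begin{equation}\label{filt}
\phi(I\cap\m^i)\subset\m^iA\quad\text{for all }i .
\end{equation}
We often consider a set of pairs $I\subset I'$ and project it to $I'$. The dimension of a fiber is at most the dimension of the space of tangent vectors $\phi$ with image in $I'/I$.

\paragraph{General lines.}
Put
\[
\p=(x,y),\qquad h=h(I)=\dim(0:_A\p),\qquad \tau=(0:_Ax),\qquad n=n(I)=\dim\tau=\ell(A/xA),
\]
and let $\kappa_i=\dim(0:_\tau y^i)$. Call $I$ \emph{tight} if $I:\p=I:\m$, that is, if $h=t$.

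\begin{lemma}\label{line}
\begin{enumerate}
\item The $\kk[[z]]$-module $I/\p I$ is the sum of $\kk[[z]]$ and a torsion module of length $h+s$. Hence $\mu(I)\le h+s+1\le n+s+1$. Moreover $t\ge2h-n$.
\item Let $I$ be tight and put $\eps=2t-t_2$. Then every $I_i$ is tight and $\mu_i\le t_{i+1}+s+1$. Also $s\le t$, $\eps\ge0$, and
\[
\kappa_1=t,\qquad \kappa_i\le\min(n,it),\qquad t_2\le\kappa_2\le2t-\ce{\eps/2}.
\]
If $\eps\le1$, then $\soc A\subset xA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $I/\p I$ maps onto $z^s\kk[[z]]$, and the kernel is the Koszul homology $H_1(x,y;A)$. The Koszul complex has Euler characteristic zero, while $H_0$ and $H_2$ have lengths $s$ and $h$. For the last claim, the subspaces $(0:(x,y))$ and $(0:(x,z))$ of $\tau$ both have dimension $h$ and meet in the socle.

(2) Let $\omega$ be the dual of $A$. Tightness says that $\p\omega=\m\omega$. Then $\p\m^i\omega=\m^{i+1}\omega$, so $I_i$ is tight. The determinant trick gives an element of $I$ congruent to $z^t$ modulo $\p$, so $s\le t$.

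The map $(x,y)\colon M_2\to M_1^2$ is injective with cokernel of dimension $\eps$. Let $\nu$ be the common corank of $x$ and $y$ as maps $M_2\to M_1$. Then $2\nu\le\eps$. By tightness $(0:_\tau y^i)=\tau\cap(0:\m^i)$, so $\kappa_2=t_2+\nu$. The remaining claims follow.
\end{proof}

\paragraph{General planes.}
Let $K_i$ be the image of $I:x^i$ in $O=\kk[[y,z]]$, and put $K=K_0$. Then
\[
\ell(O/K_i)=\ell(x^iA/x^{i+1}A)=\dim(\tau\cap x^iA).
\]
By a theorem of Brian\c{c}on~\cite{Bri} (see also~\cite{IMM}), the Jordan type of a general element of a finite local quotient of $O$ is the partition conjugate to its Hilbert function. So $y$ has Jordan type $j_1>\dots>j_s>0$ on $O/K$, and we write $K\sim(j_1,\dots,j_s)$. The numbers $\gamma_a=j_a-j_{a+1}$, with $j_{s+1}=0$, are the \emph{gaps} of $K$. Put
\[
b(K)=\sum_a\binom{j_a+1}{2}.
\]
The same notation applies to $K_i$. When $s=3$, the ideal $K$ has at least two independent cubic initial forms if and only if $j_3=1$. It has at least three if and only if $j_2=2$.

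The next lemma uses the familiar device of differentiating with respect to a general plane; compare~\cite{Gre}.

\begin{lemma}\label{plane}
\begin{enumerate}
\item We have $\m K_{i+1}\subset K_i$ and $\m(\tau\cap xA)\subset x^2A$.
\item We have $d\ge b(K)$ and $d-n\ge b(K_1)$. If $I$ is tight and $\eps\le1$, then $d\ge b(K)+t$.
\item Let $s=3$ and suppose that $I:x$ has order $2$. Then $j_3=1$. If also $j_2>2$, then $K_1$ has order $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x^{i+1}v=0$ in $A$, and let $f\in\m$. The rank of $(x+\lambda f)^{i+1}$ is constant near $\lambda=0$, so $v$ extends to a section $v(\lambda)$ of its kernel. Differentiating gives $x^i\bigl((i+1)fv+xv'(0)\bigr)=0$. This is the first claim, and the case $i=1$ gives the second.

(2) By (1), $K_k\subset K:y^k$, and the latter ideal has colength $\sum_a\max(j_a-k,0)$. Summing over $k$ gives $d\ge b(K)$. Starting from $K_1$ gives $d-n\ge b(K_1)$. If $\soc A\subset xA$, then $I_1$ has the same $K$ as $I$.

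(3) Write the initial form of an element of order $2$ as $x^av$ with $x\nmid v$. Then $x^{a+1}v$ is a cubic initial form of $I$. Differentiate $a+1$ times with respect to the plane. This shows that $K$ has the $a+2$ independent cubic initial forms $y^iz^{a+1-i}v$. If $a=0$, then $K_1$ has order $2$.
\end{proof}

Minimizing $b(K)$ gives Table~\ref{tab1}. We use it constantly, together with $\mu(I)\le n+s+1$, to bound the number of generators of an ideal of given colength.

\begin{table}[ht]
\centering
\begin{tabular}{c|ccccccccccccc}
\toprule
$n$&3&4&5&6&7&8&9&10&11&12&13&14&15\\
\midrule
$s=1$&6&10&15&21&28&36\\
$s=2$&4&7&9&13&16&21&25&31&36\\
$s=3$&&&&10&14&17&19&24&28&31&37\\
$s=4$&&&&&&&&20&25&29&32&34&40\\
$s=5$&&&&&&&&&&&&&35\\
\bottomrule
\end{tabular}
\caption{Lower bounds for the colength. In each row, larger $n$ forces colength above $40$.}\label{tab1}
\end{table}

\section{Dimension estimates in $3$-space}\label{meth}

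\subsection{A first nonsmoothable component is large}

For a general $\sigma\in\soc A$, let $j$ be the dimension of $\{u\in M_2:\m u\subset\kk\sigma\}$. Then $A/\kk\sigma$ has socle dimension $t-1+j$. The module $M_2$ embeds in $\Hom(V,M_1)$. Letting $\sigma$ run through a general basis of $M_1$, we get
\begin{equation}\label{jbound}
j\le3,\qquad jt\le t_2 .
\end{equation}

\begin{proposition}\label{lower}
Let $\mathcal Z$ be a component of $H^d$ all of whose members are local, and let $Y$ be the family of its members supported at the origin. Suppose that, for general $I$ and $\sigma$, only the smoothable component of $H^{d-1}$ passes through $I'=I+\kk\sigma$. Then
\[
\delta(Y)\le2t+1+j .
\]
\end{proposition}

\begin{proof}
Pairs $Z'\subset Z$ of degrees $d-1$ and $d$ are parametrized by the projectivization of the universal ideal over $H^{d-1}\times\A^3$. Near $(I',0)$ this base is irreducible of dimension $3d$. Put $t'=t-1+j$. The ideal $I'$ has $\mu(I')$ generators and $\mu(I')+t'-1$ relations, and by flatness this presentation lifts to the universal ideal.

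So the space of pairs is locally cut out of a $\PP^{\mu(I')-1}$-bundle by $\mu(I')+t'-1$ equations. Its dimension at $(I',I)$ is therefore at least $3d-t'$. Near that point it maps to $\mathcal Z$ with fibers of dimension at most $t-1$. Since $\dim\mathcal Z=\dim Y+3$, we get $\dim Y+t+2\ge3d-t'$.
\end{proof}

\subsection{Removing and adding small pieces}

\begin{lemma}\label{S}
Let $Y'$ be the family of ideals $I+\kk\sigma$ with $\sigma\in\soc A$ general. Then
\[
\delta(Y)\ge\delta(Y')+t+2-\rho_1 .
\]
If $I$ is tight, then $t+2-\rho_1\ge\eps+1-s$. If $I_1\not\subset\m^s$, then $Y'$ has order $s-1$ and $\delta(Y)\ge\delta(Y')+t+2$.
\end{lemma}

\begin{proof}
The pairs $(I,\kk\sigma)$ have dimension $\dim Y+t-1$. Let $i$ be the order of $\sigma$, which is the least order of a socle element. Then $\m I_1\subset\m I+I\cap\m^{i+1}$. By~\eqref{filt}, a tangent vector with image in $\kk\sigma$ vanishes on $\m I_1$, and it vanishes identically if $i<s$. So the fibers over $Y'$ have dimension at most $\rho_1$, and dimension $0$ if $i<s$. The claim for tight ideals follows from $\mu_1\le t_2+s+1$.
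\end{proof}

\begin{lemma}\label{B}
If $I$ is not tight, there are $m\ge2$ and a family $Y'$ of degree $d-m$, whose members contain members of $Y$, such that
\[
\delta(Y)\ge\delta(Y')+3m-s-2 .
\]
If $I:\p\subset\m^s$, then $Y'$ has order $s$. Otherwise it has order $s-1$, and the bound improves by $1$.
\end{lemma}

\begin{proof}
Let $m\ge2$ be the largest length of a cyclic submodule of the $\kk[[z]]$-module $(0:\p)$. The submodules $Tu\cong T/(\p,z^m)$, with $u\in(0:\p)$ general, depend on $h-m$ parameters. The same holds for a general smooth curve in place of the one defined by $\p$. Curvilinear schemes of degree $m$ at the origin depend on $2(m-1)$ parameters, and a submodule determines its annihilator. We therefore obtain a set of pairs $I\subset I+Tu$ of dimension at least $\dim Y+h+m-2$.

By Lemma~\ref{line}, $\dim\Hom(I,Tu)\le m+h+s$. Hence $\dim Y\le\dim Y'+s+2$.

If $I:\p\not\subset\m^s$, then $u$ has order $s-1$. By~\eqref{filt} the relevant tangent vectors take values in $Tzu$, and the fibers have dimension at most $m-1+h+s$.
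\end{proof}

An ideal $J$ is \emph{basically full} if $\m J:\m=J$; see~\cite{HRR}. Each proper ideal $I_i$ with $i\ge1$ has this property, because $\m I_i\subset I_{i-1}$.

\begin{lemma}\label{U}
Let $X$ be a family of basically full ideals with $\mu$ generators, and let $0\le a<\mu$. There is a family $X^+$ of the same order, and of degree larger by $a$, with
\[
\delta(X)=\delta(X^+)+a(\mu-a-3).
\]
\end{lemma}

\begin{proof}
We may assume $a>0$. For $J\in X$ choose a general $J^+$ of codimension $a$ in $J$ and containing $\m J$. It suffices to recover $J$ from $J^+$.

Let $i$ be the largest integer such that the image of $J\cap\m^i$ in $J/\m J$ has dimension at least $a$. It is constant on a dense subset of $X$. By generality, $J=J^++J\cap\m^i$ and $J^+\cap\m^{i+1}\subset\m J$. If $v\in\m^i$ and $\m v\subset J^+$, then $\m v\subset\m J$, so $v\in J$. Therefore $J=J^++(J^+:\m)\cap\m^i$.
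\end{proof}

\begin{lemma}\label{T}
Let $I$ be tight with $s\ge2$ and $\rho_1\ge2$. Suppose that $I_1\subset\m^s$ and $I_2\not\subset\m^s$. Then there is a family $Y'$ of degree $d-2$ and order $s-1$ with $\delta(Y)\ge\delta(Y')+5-s$.
\end{lemma}

\begin{proof}
A general $u\in I_2$ has order $s-1$. Put $J=I_1+\kk u$. Since $I_1=J\cap\m^s$, these ideals form a family of dimension $\dim Y_1+t_2-1$. We have $\m J=\m I_1\oplus Vu$, so $\mu(J)=\mu_1-2$.

The ideal $J$ is basically full. Indeed, let $\m v\subset\m J$. Comparing forms of degree $s$ gives $v-\lambda u\in\m^s$ for some scalar $\lambda$. Then $\m(v-\lambda u)\subset\m J\cap\m^{s+1}=\m I_1$, so $v-\lambda u\in I_1$.

Lemma~\ref{U} with $a=t-1$ now gives a family $Y'$ of dimension $\dim Y_1+t_2-1+(t-1)(\rho_1-1)$. Since $\dim Y\le\dim Y_1+t\rho_1$, we get $\dim Y-\dim Y'\le\mu_1-t_2\le s+1$.
\end{proof}

\subsection{Removing two socle layers}

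\begin{lemma}\label{Q}
Let $I$ be tight with $I_2\subset\m^s$. Put $c=\ell(\m^s/I_2)$, and let $q$ be the dimension of the space $J\subset S_s$ of initial forms of degree $s$ of $I_1$. Then $1\le q\le\rho_2$, and
\[
\delta(Y)\ge\delta(Y_2)-t\mu_2+t^2+(7-s)t-3\eps+\min(\eps,1)-\pi,
\]
where $\pi=(\rho_2-q)\min(t-\eps,\;t-\eps+q+c-N_s)$. Moreover $\pi\le\fl{w^2/4}$ for $w=\max(0,\mu_2+c-N_s-t)$.
\end{lemma}

\begin{proof}
The bounds on $q$ hold because $I_1$ has order $s$ and $\m I_2\subset\m^{s+1}$. The bound on $\pi$ follows by comparing a product with the sum of its factors.

Put $\eta=t_2+s+1-\mu_1$. By Lemma~\ref{line}, at most $\eta$ cyclic summands of the torsion of $I_1/\p I_1$ have length above $1$. So the elements $F\in I_1$ that satisfy a relation
\[
zF=xF'+yF'',\qquad F',F''\in I_1,
\]
have codimension at most $1+\eta$ in $I_1/\m I_1$. Their image in $J$ has dimension at least $q-1-\eta$.

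A tangent vector to a general fiber of $Y_1\dashrightarrow Y_2$ is a map $\psi\colon I_1/\m I_2\to M_2$. By generic smoothness it comes from a tangent vector $\phi$ to $Y$. The inclusion $\m I_1\subset I$ holds throughout the family, so $\phi(fF)=f\psi(F)$ for $f\in\m$. Hence each relation as above gives
\begin{equation}\label{rel}
z\psi(F)=x\psi(F')+y\psi(F'')\quad\text{in }M_1 .
\end{equation}

By~\eqref{filt}, $\psi$ sends the space $(I_1\cap\m^{s+1})/\m I_2$, of dimension $\rho_2-q$, into $M_2\cap\m^{s+1}A_1$. The target has dimension at most $\min(t_2,\,t_2+q+c-N_s)$. This part of $\psi$ thus has at most $(\rho_2-q)t+\pi$ parameters.

If this part vanishes, then $\psi\in\Hom(J,M_2)$. Let $W=M_1^*$ and $R=\ker(V\otimes W\to M_2^*)$, so that $\dim R=t+\eps$. The equations~\eqref{rel} are given by at least $t(q-1-\eta)$ independent tensors in the kernel of $J\otimes V\otimes W\to S_{s+1}\otimes W$. The tensors that impose no condition on $\psi$ lie in
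\[
\Theta=\ker(J\otimes R\to S_{s+1}\otimes W).
\]

By tightness, $R$ contains a $t$-dimensional subspace $R_0$ of tensors $z\otimes\xi-x\otimes\xi'-y\otimes\xi''$, one for each $\xi\in W$. Its matrix of linear forms has nonzero determinant. So $\Theta$ embeds in $J\otimes R/R_0$, and $\dim\Theta\le\eps q$.

If $\eps>0$, this inequality is strict. To see this, take $R_0\subset R_1\subset R$ with $\dim R_1=t+1$. The elements of $\Theta\cap(J\otimes R_1)$ are multiples of a single primitive vector of forms. This vector is not constant, so it has two nonproportional entries. If the intersection had dimension $q$, the ratio of these entries would map $J$ into itself, which is impossible.

So this part of $\psi$ has at most
\[
qt_2-t(q-1-\eta)+\eps q-\min(\eps,1)=(q+1+\eta)t-\min(\eps,1)
\]
parameters. Add both counts to $t\rho_1=t(t_2-t+s+1-\eta)$. This gives
\[
\dim Y-\dim Y_2\le t(\mu_2-t+s+2)-\min(\eps,1)+\pi,
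\]
which is the claim.
\end{proof}

\subsection{Removing planar pieces}

In this subsection $I$ is tight. Put
\[
\tau^{(2)}=\tau\cap(0:\m^2),\qquad e=n-\kappa_2,\qquad \Delta=n-\ell(O/K_1).
\]
Let $r$ be the least rank on $\tau^{(2)}$ of a nonzero linear form in $y,z$.

\begin{lemma}\label{P}
Let $Y'$ be the family of ideals $I:x$, of degree $d-n$. Its order is $s-\iota$ with $\iota\in\{0,1\}$.
\begin{enumerate}
\item Put $G=2n-\sum_a\kappa_{\gamma_a}$. Then
\[
\delta(Y)\ge\delta(Y')+G+\max(\Delta,\iota).
\]
If $\iota=1$ and some $\kappa_{\gamma_a}$ equals $n$, the bound improves by $1$. Also $G\ge\max(2n-tj_1,\;n-tj_2)$.
\item Put $G'=\min(n,2r)$ if $s=2$. If $s=3$, let $G'$ be the minimum of $0$ and any one of the numbers
\[
r-t\ \text{ (if some gap is $1$)},\qquad 2r-t\ \text{ (if $j_3=1$)},\qquad n-2t+r\ \text{ (if $j_2=2$)}.
\]
Then $\delta(Y)\ge\delta(Y')+G'$. If $I_2\subset\m^s$, the bound improves by $\iota$.
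\end{enumerate}
\end{lemma}

\begin{proof}
A tangent vector $\phi$ to a fiber of $Y\dashrightarrow Y'$ vanishes on $x(I:x)$. By~\eqref{filt} it is a map $K\to\tau\cap\m^sA$.

(1) Filter $K$ by the ideals $K\cap(y^{j_a})$. The smallest is the free module $(y^{j_1})$. The successive quotients are cyclic, generated by elements $y^{j_{a+1}}(z^a+\cdots)$, and are killed by $y^{\gamma_a}$. For any finite length $O$-module $M$ this gives
\begin{equation}\label{hom}
\dim\Hom(K,M)\le\ell(M)+\sum_a\dim(0:_My^{\gamma_a}).
\end{equation}
The first term accounts for the value on $y^{j_1}$. Since $y^{j_1}\in I+(x)$ throughout the family, $\phi(y^{j_1})$ lies in $\tau\cap xA\cap\m^sA$. This space has codimension at least $\max(\Delta,\iota)$ in $\tau$. The claims follow, the last one from $\kappa_i\le\min(n,it)$.

(2) If $\mu(K)\le s$, then $\dim\Hom(K,\tau)\le sn$ and we are done. Otherwise $K$ has a minimal presentation with $s+1$ generators and $s$ relations, and $\Hom(K,\tau)$ is the kernel of a map $\tau^{s+1}\to\tau^s$. The rank of this map is at least the rank of its linear part $\Lambda$ on the graded module associated with the socle filtration of $\tau$. On that module $y$ has rank $n-t$, and every nonzero linear form has rank at least $r$.

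The torsion of $K/yK$ has length $s$ and $s$ generators. So $\Lambda$ has rank $s$ at $y=0$. In Kronecker's normal form, $\Lambda$ is the sum of a bidiagonal $k\times(k+1)$ block and a square block $z+yC$ with $C$ triangular. Its rank on our module is therefore at least $k(n-t)+(s-k)r$.

The parts of degree $s$ of the generators of $K$ form a vector in the kernel of $\Lambda$, so they span at most $k+1$ dimensions. For $s=3$ this gives $k\ge1$ if $j_3=1$, and $k\ge2$ if $j_2=2$.

Finally let $s=3$ and $k=0$, and suppose some gap is $1$. If $C$ were scalar, there would be a cyclic module $M$ of length $2$ with $yM\ne0$ and $\dim\Hom(K,M)=8$. This contradicts~\eqref{hom}. So $C$ is block triangular with a nonscalar $2\times2$ diagonal block, which we may take to have a nonzero off-diagonal entry. The rank is then at least $n-t+r$.

If $I_2\subset\m^s$, the same estimates apply to $\tau\cap\m^sA$ with the same $t$ and $r$. The resulting bounds increase strictly with the length of the module, which gives the improvement.
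\end{proof}

\begin{lemma}\label{str}
Suppose that $\kappa_2-r>t$. There is a family $Y'$ of degree $d-2$, consisting of ideals between $I$ and $I_2$, with
\[
\delta(Y)\ge\delta(Y')+3-\sum_a\min(\gamma_a,2)+(n-t-2r-2e).
\]
\end{lemma}

\begin{proof}
Let $E\subset\tau^{(2)}$ be the kernel of a linear form of rank $r$. For general $u\in E$, the module $M=Tu$ has basis $u,yu$. These modules depend on $\kappa_2-r-2$ parameters. The linear part of $x$ moves in $\PP^2$, and $M$ is killed by only a pencil of linear forms. Letting $x$ vary therefore gives at least $\kappa_2-r-1$ parameters.

There is an exact sequence $0\to\tau\xrightarrow{x}I/xI\to K\to0$. A tangent vector $I\to M$ restricts to a map $\psi\colon\tau\to M$, which strictly increases orders by~\eqref{filt}. Since $u$ has least order in $E$, we get $\psi(E)\subset yM$. Thus $\psi$ factors through $\tau/yE$, which has length $e+r+t$. As $M$ has simple socle, this length bounds the number of parameters for $\psi$. By~\eqref{hom}, the fibers have dimension at most $e+r+t+2+\sum_a\min(\gamma_a,2)$. The claim follows.
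\end{proof}

\section{Proof of the main theorem}\label{cases}

Put $g_1(d)=d+2$, and define $g_2,\dots,g_5$ by Table~\ref{tab2}. An ideal of colength at most $40$ has order at most $5$.

\begin{table}[ht]
\centering
\begin{tabular}{c|cccccccccc}
\toprule
$d$&4--8&9&10&11--13&14--16&17--19&20--40\\
$g_2$&$d+4$&12&13&14&15&16&17\\
\midrule
$d$&10--11&12--13&14--17&18--19&20--28&29&30--36&37--38&39&40\\
$g_3$&14&15&16&17&18&17&16&15&14&13\\
\midrule
$d$&20--21&22--29&30--38&39--40\\
$g_4=g_5$&18&19&17&16\\
\bottomrule
\end{tabular}
\caption{Lower bounds for $\delta$.}\label{tab2}
\end{table}

\begin{proposition}\label{upper}
A family $Y$ of order $s$ and degree $d\le40$ satisfies $\delta(Y)\ge g_s(d)$. If $s=1$ and its general member is not curvilinear, then $\delta(Y)\ge d+3$.
\end{proposition}

We prove this by induction on $d$ in Sections~\ref{red}--\ref{four}, and deduce Theorem~\ref{main} in Section~\ref{end}. The following consequence of the induction hypothesis will be used often. Let $X$ be a family of basically full ideals of order $s'$ and degree $d'$ with $\mu$ generators. Lemma~\ref{U} with $a=\ce{(\mu-3)/2}$ gives
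\begin{equation}\label{up}
\delta(X)\ge g_{s'}(d'+a)+\fl{(\mu-3)^2/4},\qquad\text{provided } d'+a<d .
\end{equation}

\subsection{Order one, and reduction to tight ideals}\label{red}

Let $s=1$. If $I$ is not tight, Lemma~\ref{B} gives $\delta(Y)\ge d+2m-1\ge d+3$. If $I$ is tight, let $t_p=1$ be the last nonzero $t_i$. Then
\[
\dim Y\le\sum_{i<p}t_i(t_{i+1}-t_i+2)=2d-2-\tfrac12\Bigl(t_1^2-1+\sum_{i<p}(t_{i+1}-t_i)^2\Bigr).
\]
The bracket is positive unless all $t_i$ equal $1$, which is the curvilinear case.

Now let $s\ge2$. Table~\ref{tab2} satisfies
\[
g_s(d)\le g_{s-1}(d-1)+3,\qquad g_s(d)\le g_{s-1}(d-m)+3m-s-1\quad(m\ge2).
\]
For $s=2$ these are to be read with the bound for noncurvilinear families, since the ideals that arise have embedding dimension two. So Lemmas~\ref{S} and~\ref{B} settle the case $I:\p\not\subset\m^s$.

Assume that $I:\p\subset\m^s$. Then $(x,y)\colon S_{s-1}\to(\m^s/I)^2$ is injective. This excludes $s=5$, and it forces $d\ge25$ if $s=4$. In the remaining range $g_s(d)\le g_s(d-m)+3m-s-2$, so by Lemma~\ref{B} we may assume that $I$ is tight.

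If $\rho_1\le1$, Lemma~\ref{S} suffices. If $\rho_1\ge2$ and $I_2\not\subset\m^s$, Lemma~\ref{T} suffices. Hence we may assume that $I_2\subset\m^s$, so that
\[
d=\binom{s+2}{3}+c+3t-\eps,\qquad t\ge s .
\]
Lemma~\ref{S} gives $\delta(Y)\ge g_s(d-1)+\eps+1-s$. This leaves the following cases:
\begin{itemize}
\item $s=2$ and $\eps\le1$;
\item $s=3$, and either $\eps\le1$, or $\eps=2$ with $d\in\{18,20\}$;
\item $s=4$ and $\eps\le2$.
\end{itemize}

Put $L=d-n$, $a=\ce{(\mu_2-3)/2}$ and $v=\mu_2-3-2t$. Since $\mu_2\le2t_2+t+1$, we have $a<t+t_2$. So Lemma~\ref{Q} and~\eqref{up} combine to give
\begin{equation}\label{QU}
\delta(Y)\ge g_s\bigl(\ell(A_2)+a\bigr)+(4-s)t-3\eps+\min(\eps,1)+\fl{v^2/4}-\pi .
\end{equation}

\subsection{Order two}

If $c\le2$, then $\mu_2\le6$, $\pi\le0$ and $\ell(A_2)+a\le8$. By~\eqref{QU},
\[
\delta(Y)\ge d+4-\eps+\ce{v/2}+\fl{v^2/4}\ge d+3 .
\]
This suffices, because $d\ge9$.

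Let $c\ge3$. The module $xA\cong T/(I:x)$ contains $\soc A$, so it is not curvilinear. Hence Lemma~\ref{P} gives $\delta(Y)\ge g_2(L)+\max(G,G')$. When $L\ge10$, a gain of $n/3$ is enough.

If $t=2$, then $G\ge\max(2j_2,n-2j_2)\ge n/2$. Since $d\ge\max(12,b(K)+2)$, the pairs $(n,L)$ with $L\le9$ are
\[
(3,9),\ (4,8),\ (4,9),\ (5,7),\ (5,8),\ (5,9),\ (6,9).
\]
For each of them $g_2(L)+\ce{n/2}\ge g_2(L+n)$.

If $t\ge3$, then $L\ge10$. If some gap is $1$, then $G\ge n-t\ge n/3$. If both gaps are at least $3$, then $L\ge21$ and $G\ge0$.

Otherwise either $K\sim(4,2)$, or $n\ge7$ and $L\ge14$. In both cases a gain of $2$ suffices. We have $G'\ge2$ if $r>0$. We also have $G\ge e$, and $G=2e$ for $K\sim(4,2)$. So we may assume that $r=0$ and $e\le1$, with $e=0$ if $n=6$. Then $n-t-2e\ge2$, and Lemma~\ref{str} gives $\delta(Y)\ge g_2(d-2)+1\ge g_2(d)$.

\subsection{Order three}

We have $g_2(L)+1\ge g_3(L)$ for $L\ge10$. So Lemma~\ref{P} gives
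\begin{equation}\label{P3}
\delta(Y)\ge g_3(L)+G,\qquad \delta(Y)\ge g_3(L)+G' .
\end{equation}
The first bound improves by $1$ if $\Delta\ge2$, or if $\Delta=1$ and $\iota=0$.

\paragraph{Case $t=3$.}
The numbers $2n-3j_1$ and $n-3j_2$ have sum $3j_3$, so $G\ge2$. This suffices if $L\ge14$. Let $L\le13$, and recall that $d\ge18$.
\begin{itemize}
\item If $n=6$, then $G=3$ and $L\ge12$.
\item If $n=7$ and $\eps\ge1$, then $G\ge3$, which suffices for $L=11,12,13$.
\item If $n=7$ and $\eps=0$, then $c\le1$, $\pi\le0$ and $\mu_2\ge7$. So~\eqref{QU} gives $\delta(Y)\ge15+3$.
\item If $n\ge8$, then $\Delta\ge2$, because $b(K_1)\le13$. So $\delta(Y)\ge g_3(L)+3$, with $L\ge10$. This suffices unless $d=20$ and $K\sim(4,3,2)$, and in that case $G\ge6$.
\end{itemize}

\paragraph{Case $t\ge4$ and $\eps=2$.}
Here $d=20$, $t=4$, $I_2=\m^3$ and $I_1=J+\m^4$ with $\dim J=4$. If $\mu_1\le9$, Lemma~\ref{S} gains $1$, which suffices.

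If $\mu_1=10$, then $\eta=0$ in the proof of Lemma~\ref{Q}. So $J$ has three linear syzygies whose matrix has rank $3$. Either $J$ has a common linear factor, or it is spanned by the maximal minors of a $3\times4$ matrix of linear forms. These loci have dimensions $10$ and $12$. Hence $\dim Y\le12+24$ and $\delta(Y)\ge24$.

From now on $\eps\le1$, so $b(K)\le d-t$.

\paragraph{Case $t\ge6$.}
Here $\ell(A_2)\le23$, so $t_2<\mu_2\le13$. Thus $t=6$, $\mu_2\in\{12,13\}$ and $22\le\ell(A_2)+a\le28$. We have $\pi=0$ unless $\eps=1$ and $\mu_2=13$, and then $\pi\le5$ and $v=-2$. In all cases~\eqref{QU} gives $\delta(Y)\ge18$.

\paragraph{Case $t\in\{4,5\}$ and $c\le6$.}
Here $\mu_2\le11$, with equality only if $c\ge4$. We use~\eqref{QU} with $\pi\le\fl{w^2/4}$. For $(t,\eps)=(4,1)$ it gives the following bounds:
\begin{itemize}
\item $15+3$ if $\mu_2\in\{8,9\}$;
\item $16+2$ if $\mu_2=10$ and $c\le5$, and $18+1$ if $\mu_2=10$ and $c=6$;
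\item $17+2$, $17+1$ and $18$ if $\mu_2=11$ and $c=4,5,6$ respectively.
\end{itemize}
For $(t,\eps)=(4,0)$ the bounds are larger by $2$. For $t=5$ we have $\mu_2\ge10$ and $\pi\le1\le\fl{v^2/4}$, so $\delta(Y)\ge16+3$.

\medskip
The cases with $t\in\{4,5\}$ and $c\ge7$ remain. In them $b(K)\le36$. So $K$ has two gaps equal to $1$, or a gap $1$ and a gap $2$, or else $K\sim(6,4,2)$.

\paragraph{Case $t=4$ and $c\ge7$.}
Here $d\ge29-\eps$. From the list of gaps, $G\ge-2$ always. Also $G\ge-1$ if $n=7$, and $G\ge0$ if $n=8$. By~\eqref{P3} this suffices for $d\ge30$.

Let $d\in\{28,29\}$. If $n=8$, then $g_3(L)=18$. If $K\sim(4,3,2)$ or $K\sim(6,2,1)$, then $G\ge1$. If $K\sim(5,3,2)$, then $G=2\eps$. These bounds suffice, and two types are left.

For $K\sim(4,2,1)$ we have $\eps=1$ and $e=0$. If $r\ge1$, then $G'=0$. If $r=0$, Lemma~\ref{str} gains $2$.

For $K\sim(5,3,1)$ we have $G=2\eps-2$ and $b(K_1)\le L\le20$. So $K_1$ is neither $K$ nor of type $(5,3)$. By Lemma~\ref{plane}(3), either $\Delta\ge2$, or $\Delta=1$ and $\iota=0$. Hence $\delta(Y)\ge g_3(L)+2\eps-1\ge g_3(d)$.

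\paragraph{Case $t=5$ and $d\ge37$.}
If $n=9$, a gain of $-1$ in~\eqref{P3} suffices. We have $G=-1$ unless $K\sim(5,3,1)$. For that type, $G'\ge-1$ if $r\ge2$. If $r\le1$, Lemma~\ref{str} gives $\delta(Y)\ge g_3(d-2)$.

If $n\ge10$, a gain of $-3$ suffices. Two gaps equal to $1$ give $G\ge0$.

If $K\sim(6,4,2)$, then $d\ge39$, $G\ge-6$ and $\iota=0$. From $b(K_1)\le L$ we get $\Delta\ge41-d$. So Lemma~\ref{P} gives $\delta(Y)\ge18-6+41-d=g_3(d)$.

Otherwise $G\ge e-5$ and $G'\ge\min(0,r-5)$, so we may assume that $e\le1$ and $r\le1$. Then Lemma~\ref{str} gains at least $n-7-2r-2e$. This is nonnegative unless $n=10$ and $e=r=1$. In that case either $K\sim(5,3,2)$ and $G=-3$, or $K\sim(6,3,1)$ and $G'=-3$.

\paragraph{Case $t=5$, $c\ge7$ and $d\le36$.}
Here $d\ge31$, and we need $\delta(Y)\ge16$. We have $17\le\ell(A_2)\le22$, so $\mu_2\le13$. For $\mu_2=10,11,12$, inequality~\eqref{up} gives $\delta(Y_2)\ge30,34,38$ respectively.

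If $\mu_2=13$, then $t_3=9$, $10\le\ell(A_3)\le13$ and $\mu_3\in\{9,10\}$. By~\eqref{layer} and~\eqref{up}, applied to $Y_3$,
\[
\delta(Y_2)\ge\min(14+9+27,\;16+12+18)=46 .
\]
Now Lemma~\ref{Q} gives
\[
\delta(Y)\ge\delta(Y_2)-5\mu_2+45-2\eps-(\rho_2-q)(5-\eps).
\]
This is at least $16$ unless $\eps=q=1$.

Let $\eps=q=1$. Then $K$ has only one cubic initial form, so $j_3\ge2$ and $\iota=0$. The possible types are
\[
(4,3,2),\quad(5,3,2),\quad(5,4,2),\quad(6,3,2),\quad(5,4,3),
\]
with $G\ge-1,-3,-1,-3,2$ respectively. Since $g_3(L)=18$, we are done unless $G=-3$ and $\Delta=0$. In that case $d\ge n+b(K)$, which forces $K\sim(5,3,2)$. We also have $\tau\subset xA$. If $r=0$, Lemma~\ref{str} gains $1$. So assume that $r\ge1$.

The image of $(x,y)\colon M_2\to M_1^2$ is a hyperplane, with equation $\xi_1(xu)+\xi_2(yu)=0$. The functionals $\xi_1,\xi_2\in M_1^*$ are nonzero, and $y\tau^{(2)}=\ker\xi_2$.

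Suppose first that $\xi_1$ and $\xi_2$ are independent. For $\sigma\in M_1$ define $u_\sigma\in M_2$ by
\[
xu_\sigma=\xi_2(\sigma)\sigma,\qquad yu_\sigma=-\xi_1(\sigma)\sigma .
\]
If $zu_\sigma\in\kk\sigma$ for all $\sigma\in\ker\xi_2$, then $z$ acts on $\tau^{(2)}$ as a multiple of $y$, contrary to $r\ge1$. So $zu_\sigma\notin\kk\sigma$ for general $\sigma$, and $I+\kk\sigma$ is not tight. Apply Lemma~\ref{S}, which loses at most $1$, and then Lemma~\ref{B}, which gains at least $1$. This gives $\delta(Y)\ge16$.

Suppose now that $\xi_1$ and $\xi_2$ are proportional, with kernel $\Sigma$. By Lemma~\ref{plane}(1), $\Sigma\subset x^2A$. If $\Sigma$ moves when $y$ varies with $x$ fixed, then $\soc A\subset x^2A$. If it does not, then by symmetry $\Sigma$ depends on neither $x$ nor $y$. Either way, a fixed subspace of $\soc A$ of dimension at least $4$ lies in $x^2A$ for general $x$. The quotient of $A$ by this subspace still has $K_0=K_1=K$, so its length is at least $10+24$. Thus $d\ge38$, a contradiction.

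\subsection{Order four}\label{four}

Here $d\ge30$. We need $\delta(Y)\ge17$, or only $\delta(Y)\ge16$ when $d\ge39$.

\paragraph{Case $t=4$.}
If $2n-4j_1$ and $n-4j_2$ were both negative, we would have $j_2+3<j_1<3j_2-3$. This forces $j_2\ge4$ and $j_1\ge8$, so $b(K)\ge50$. Hence $G\ge0$. Since $18\le L\le30$, Lemma~\ref{P} gives $\delta(Y)\ge g_{4-\iota}(L)+\iota\ge17$.

\paragraph{Case $t=5$.}
If $\eps=0$, then $c\le5$ and $\mu_2\le16$, so $\pi\le0$. Now~\eqref{QU} gives $\delta(Y)\ge17$.

Let $\eps\ge1$, so that $\kappa_2\le9$ and $d\ge33$. If $n=10$, then $G=0$ and we finish as for $t=4$.

If $n\ge11$, then $20\le L\le29$, and $\Delta\ge1$ when $L<25$. Thus $\delta(Y')+\max(\Delta,\iota)$ is at least $19$ if $L\le28$. It is at least $18$ if $L=29$, which forces $d=40$. So $G\ge-2$ suffices.

This holds for $n\ge14$, where $j_1\le6$. It also holds for the types
\[
(5,3,2,1),\quad(5,4,2,1),\quad(5,4,3,1),\quad(6,4,2,1),\quad(7,3,2,1).
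\]
The only other type is $(6,3,2,1)$. There $G\ge-3$, with equality only if $\kappa_3=n$. We have $\Delta\ge1$, and $\Delta\ge2$ if $L<25$. This supplies the missing unit when $\iota=0$. When $\iota=1$, the improvement in Lemma~\ref{P}(1) supplies it.

\paragraph{Case $t\ge6$.}
Here $t\le7$, $c\le4$, $t_3\le10$, $\mu_2\le15$ and $\pi\le0$. Lemma~\ref{Q} gives
\[
\delta(Y)\ge\delta(Y_2)-6\mu_2+49\quad(t=6),\qquad \delta(Y)\ge\delta(Y_2)-7\mu_2+65\quad(t=7).
\]
So it suffices to show that $\delta(Y_2)\ge6\mu_2-32$. If $c=4$, then $d=40$, and $6\mu_2-33$ is enough.

By~\eqref{filt}, the fibers of $Y_2\dashrightarrow Y_3$ have dimension at most $c\rho_3$. The family $Y_3$ has order $s'\ge3$ and degree $20+c-t_3$. Apply~\eqref{up} to it, and use $(\mu_3-3)^2/4=(\mu_3-9)^2/4+3\mu_3-18$. This gives
\[
\delta(Y_2)\ge6t_3+g_{s'}(d')-18+\fl{(\mu_3-9)^2/4}+(3-c)\rho_3,
\]
where $d'=20+c-t_3+\ce{(\mu_3-3)/2}$. We have $14\le d'\le30$, so $g_{s'}(d')\ge16$.

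If $c\le3$ or $\rho_3=0$, then $\delta(Y_2)\ge6t_3-2\ge6\mu_2-32$.

Let $c=4$ and $\rho_3>0$. If $\mu_2\le11$, then~\eqref{up} applied to $Y_2$ gives
\[
\delta(Y_2)\ge19+\fl{(\mu_2-3)^2/4}\ge6\mu_2-31 .
\]
Otherwise $t_3\ge7$. We have $\fl{(\mu_3-9)^2/4}-\rho_3\ge t_3-10$. Also $g_{s'}(d')+t_3\ge25$, because $20\le d'\le22$ when $t_3=7$, and $19\le d'\le20$ when $t_3=8$. Hence $\delta(Y_2)\ge6t_3-3\ge6\mu_2-33$.

This completes the proof of Proposition~\ref{upper}.\qed

\subsection{Conclusion}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $d\le40$ is least such that $H^d$ has a nonsmoothable component. Then $d\ge12$ by~\cite{DJNT}. All members of this component are local, since a disjoint union of smoothable schemes is smoothable. Let $Y$ be as in Proposition~\ref{lower}. It is a component of the punctual Hilbert scheme, so it is $\Aut(T)$-invariant.

Put $\mu=\mu_1$ and $\lambda=t+2-\rho_1=2t+2-\mu$. We contradict Proposition~\ref{lower} by showing that
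\begin{equation}\label{goal}
\delta(Y)\ge2t+2+j=\mu+\lambda+j .
\end{equation}

Apply Lemma~\ref{S} twice. The ideal $I'=I+\kk\sigma$ has socle dimension $t-1+j$. The ideal $\m(I':\m)$ contains $\m I_1$, and strictly so if $j>0$. So the first step gains $\lambda$. The second gains at least $\lambda-2$, and at least $\lambda-1+j$ if $j>0$.

If $\rho_1\le2$, this already gives $\delta(Y)\ge2t+10$. So assume that $\rho_1\ge3$. Put $\beta_i=g_s(d-i)$ if $s\le3$. If $s\ge4$, put $\beta_i=17$ when $d-i\le38$ and $\beta_i=16$ otherwise. A step that lowers the order gains at least $3$ more than stated, and it lowers the available bound by at most $2$. Hence
\begin{equation}\label{steps}
\begin{gathered}
\delta(Y)\ge\max(\beta_0,\;\beta_1+\lambda,\;\beta_2+2\lambda-2),\\
\delta(Y)\ge\beta_2+2\lambda-1+j\quad\text{if }j>0 .
\end{gathered}
\end{equation}
By~\eqref{layer}, the goal~\eqref{goal} also follows from
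\begin{equation}\label{goal1}
\delta(Y_1)\ge t(\mu-1-t)+2+j .
\end{equation}
Finally, suppose that $t_2\in\{11,12\}$, and that $I_2$ has order at most $3$ and colength at most $23$. Then $\mu_2\le13$, and \eqref{layer} and~\eqref{up} give
\begin{equation}\label{big}
\delta(Y_1)\ge17+\fl{(\mu_2-3)^2/4}+t_2(3-\rho_2)\ge
\begin{cases}53&\text{if }t_2=11,\\66&\text{if }t_2=12.\end{cases}
\end{equation}

\emph{Case $t\le5$.} We have $\beta_0\ge14$, except that $\beta_0=13$ for $(s,d)=(3,40)$. So only $t=5$ with $j\ge2$ needs attention. If $j=3$, then $t_2\ge15$ by~\eqref{jbound}. This forces $I_1=\m^5$, and then $\beta_0=16$ suffices.

Let $j=2$ and $(s,d)=(3,40)$. If $I$ is not tight, Lemma~\ref{B} gives $\delta(Y)\ge16$. If $I$ is tight, then $M_2\cong M_1^2$, and $j=2$ forces $r=0$. Since $n\le12$ and $\kappa_2=10$, Lemma~\ref{str} gives $\delta(Y)\ge15$.

From now on $t\ge6$. By~\eqref{jbound} and Table~\ref{tab1}, we have $j\le2$, and $j\le1$ if $t\ge7$.

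\emph{Case $t\ge6$ and $s\le3$.} If $\mu\le14$, then $\lambda\ge0$. Also $\beta_1\ge\mu$ and $\beta_2\ge\mu+1$, because $\mu\ge12$ forces $d\ge23$. So~\eqref{steps} suffices.

Otherwise $\mu\in\{15,16\}$ and $\mu-4\le h(I_1)\le n(I_1)\le12$. If $\mu=16$, then $t_2=12$ by Lemma~\ref{line}(1). The right side of~\eqref{goal1} is at most $52$ for $\mu=15$, and at most $59$ for $\mu=16$. So~\eqref{big} settles the case $t_2\ge11$.

If $t_2\le10$, then $\mu=15$ and $I$ is not tight. Lemma~\ref{B} gives $\delta(Y)\ge16$, which covers $t=6$ and $(t,j)=(7,0)$. The other values follow from~\eqref{steps}, since $\beta_2\ge15$.

\emph{Case $t\ge6$ and $s\ge4$.} We have $\mu\le18$ if $t\ge7$, and $\mu\le17$ if $\ell(A_1)\le31$. The bounds~\eqref{steps} prove~\eqref{goal}, except possibly when $\mu\ge17$ and
\[
t=7,\ j=1,\ d\in\{39,40\},\qquad\text{or}\qquad t=8,\ d=40,\ (\mu,j)\ne(17,1).
\]
In these cases $I_1$ has order $4$ and colength $32$ or $33$. By~\eqref{goal1}, it suffices to prove that $\dim Y_1\le21$ in colength $32$. In colength $33$ it suffices to prove that $\dim Y_1\le33$ if $\mu=17$, and that $\dim Y_1\le26$ if $\mu=18$.

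Let $J$ be the space of quartic initial forms of $I_1$. We first reduce to $\dim J\le3$. We have $n(I_1)\in\{12,13\}$.
\begin{itemize}
\item If $n(I_1)=12$, then $\mu=17$, $t_2=12$ and $\ell(A_2)\le21$. If $I_2$ has order at most $3$, then \eqref{big} proves~\eqref{goal1}. Otherwise $\dim J\le\rho_2\le3$.
\item If $n(I_1)=13$, the plane section of $I_1$ has type $(5,4,3,1)$. It is also the plane section of $I_1+\m^5$. That ideal therefore has colength at least $32$, so again $\dim J\le3$.
\end{itemize}

If $\dim J=2$, then $I_1=J+\m^5$ has colength $33$, and $\dim Y_1\le26$.

Let $\dim J=3$. The Hilbert function of $A_1$ is $(1,3,6,10,12)$ or $(1,3,6,10,12,1)$. In the second case the ideal of initial forms has at most one sextic generator, by Macaulay's bound. In both cases $\mu\le24-\dim VJ$. So $J$ has two independent linear syzygies, and its basis is proportional to their $2\times2$ minors. Thus $J$ has a common quadratic factor, and it depends on at most $5+9=14$ parameters. This settles colength $32$.

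If $\dim VJ=6$, which holds whenever $\mu=18$, the three residual quadrics share a linear factor \cite[\S3.2]{DJNT}. Then $J$ depends on at most $9$ parameters. In colength $33$, the ideal $I_1$ is determined by $J$, a hyperplane of $S_5/VJ$, and a linear functional on $J$. So $\dim Y_1\le14+13+3=30$ if $\dim VJ=7$, and $\dim Y_1\le9+14+3=26$ if $\dim VJ=6$. This proves~\eqref{goal}.
\end{proof}

\section{Smoothability of schemes with small plane sections}\label{last}

\begin{lemma}\label{small}
Let $Y$ be a family of degree $d\ge20$ whose general member has a general plane section of degree $n\le8$. Then $\delta(Y)\ge17$.
\end{lemma}

\begin{proof}
We have $s\le3$, so Proposition~\ref{upper} covers $d\le28$. For $d\ge29$ we use induction, noting that the hypothesis passes to quotients of $A$.

If $I$ is not tight, apply Lemma~\ref{B}. Should $d-m$ be less than $20$, the gain alone exceeds $17$. If $I$ is tight and $\eps\ge2$, apply Lemma~\ref{S}.

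If $I$ is tight and $\eps\le1$, then $2t-1\le n\le8$. We apply Lemma~\ref{P}, with $d-n\ge21$. For $s\le2$ we have $G\ge0$. For $s=3$ two gaps equal $1$, so $G\ge n-2t$. This is nonnegative unless $t=4$ and $K\sim(4,2,1)$. In that case $G'=0$ if $r\ge1$, and Lemma~\ref{str} gains $2$ if $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eight}]
The hypothesis says that some polynomial acts on $\mathcal O_Z$ with all eigenspaces of dimension at most $8$. It defines an open subset of $H^d$, and it passes to subschemes.

Let $d$ be least such that a nonsmoothable component meets this open set. Then $d>40$ by Theorem~\ref{main}. The members of the component are local, and Proposition~\ref{lower} applies to it. Its general member has $t\le8$, $t_2\le8$ and $\mu_1\le12$.

If $t\le6$, Lemma~\ref{small} gives $\delta(Y)\ge17\ge2t+2+j$. If $t\ge7$, then $j\le1$ and $t+2-\rho_1\ge4$. Lemmas~\ref{S} and~\ref{small} then give $\delta(Y)\ge21>2t+2+j$. Both cases contradict Proposition~\ref{lower}.
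\end{proof}

\begin{remark}[Limits of the method]
The bound $40$ comes from the losses for tight ideals of orders three and four, and we do not expect it to be optimal. However, Proposition~\ref{lower} alone cannot close the gap to $78$. The ideals with Hilbert function $(1,3,6,10,15,16,8)$ have colength $59$ and socle dimension at least $8$. By \cite[Theorem~1.1]{Siv26} they form a locus of dimension at least $160$, so $\delta\le17\le2t+1$ there. A different argument is needed to exclude such a family as a component.
\end{remark}

\end{document}
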